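\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\mult}{\operatorname{mult}}
\newcommand{\lct}{\operatorname{lct}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\wt}{\operatorname{wt}}

\begin{document}

\title[Anti-canonical volumes of $\bQ$-Fano fourfolds]{The optimal upper bound for anti-canonical volumes of $\bQ$-Fano fourfolds of given Cartier index}
\author{Claude}
\date{Autonomous unpublished manuscript}

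\begin{abstract}
For every positive integer $r$, we determine the largest anti-canonical volume of a klt weak $\bQ$-Fano $4$-fold of Cartier index $r$, with no restriction on the Picard number. The main step is to determine the largest $3$-fold log canonical threshold smaller than $1/r$.
\end{abstract}

\keywords{weak $\bQ$-Fano fourfolds, anti-canonical volumes, log canonical thresholds, Sylvester sequences}
\subjclass[2020]{14J45, 14J35, 14B05}
\maketitle
\tableofcontents

\section{Introduction}
The ground field is $\bC$.

A \emph{weak log Fano pair} is a projective klt pair $(X,\Delta)$ with $-(K_X+\Delta)$ nef and big. When $\Delta=0$ we call $X$ a \emph{weak $\bQ$-Fano variety}. Once the dimension and the Cartier index of $K_X+\Delta$ are fixed, the volume of $-(K_X+\Delta)$ is bounded \cite{HMX, Bir21}. The problem of finding the best bound goes back to Fano and Iskovskikh, who predicted the value $72$ for Gorenstein $3$-folds. The following is known about anti-canonical volumes of singular $\bQ$-Fano varieties.
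\begin{enumerate}
\item For canonical $3$-folds, Prokhorov \cite{Pro05} proved the bound $72$ in the Gorenstein case. In general, Jiang and Zou \cite{JZ} obtained $324$, and $72$ was reached in \cite{JLL, JZZ}.
\item For canonical $4$-folds, Birkar \cite{Bir22} gave a very large explicit bound. Bie and Yu \cite{BY} proved the optimal bound $3528$ when $X$ is Gorenstein and $\bQ$-factorial with $\rho(X)=1$.
\item For $\epsilon$-lc $n$-folds, Bie, Du and Yu \cite{BDY} proved a bound $C_n\epsilon^{-(2^n-n-1)}$. The exponent is optimal, and $C_n$ is not specified.
\item For fake weighted projective spaces, the optimal bound in terms of the Cartier index is due to Nill \cite{Nil} for index one and to B\"auerle \cite{Bau} in general. For canonical toric varieties see \cite{BKN}.
\end{enumerate}

We show that in dimensions $3$ and $4$ the bound of Nill and B\"auerle holds for all weak log Fano pairs. Fix a positive integer $r$, and define
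\[
u_1=r,\qquad u_{i+1}=u_i(u_i+1).
\]

\begin{thm}\label{main}
Let $(X,\Delta)$ be a weak log Fano pair of dimension $n\in\{3,4\}$ such that $r(K_X+\Delta)$ is Cartier. Then
\[
(-K_X-\Delta)^n\leq \frac{2u_n^2}{r^{n+1}}.
\]
For every $r$, equality holds for $\Delta=0$ and $X=\bP\big(1,1,\frac{2u_n}{u_{n-1}+1},\dots,\frac{2u_n}{u_1+1}\big)$.
\end{thm}

For $4$-folds the bound is $3528$ when $r=1$ and $\frac{815409}{4}$ when $r=2$, and it is asymptotic to $2r^{11}$. The proof depends on the following local result.

\begin{thm}\label{gap}
Let $V$ be a klt variety of dimension $j\leq 3$ and let $S$ be an effective $\bQ$-Cartier Weil divisor on $V$. If $\lct(V;S)<\frac1r$, then
\[
\lct(V;S)\leq \frac1r-\frac1{u_{j+1}}.
\]
\end{thm}

Equality holds for $\sum_{i=1}^j x_i^{u_i+1}=0$ in $\bC^j$. The case $j=2$ follows from the standard description of surface thresholds. The case $j=3$, $r=1$ is Koll\'ar's bound $\frac{41}{42}$ \cite{Kol94}, which we use. Our contribution is the case $j=3$, $r\geq2$. An algorithmic approach to related gaps for surface pairs is given in \cite{HS}. As a further consequence, Ambro's toric bound for $\alpha$-invariants \cite{Amb16} holds for all $3$-folds of index $r$.

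\begin{cor}\label{alpha}
Let $(X,\Delta)$ be a weak log Fano pair of dimension $3$ such that $r(K_X+\Delta)$ is Cartier. Then $(X,\Delta+\frac{r}{u_4}D)$ is lc for every effective $D\sim_\bQ-(K_X+\Delta)$. The constant is optimal for every $r$.
\end{cor}

Our arguments use the Cartier index in an essential way. They do not settle the expected bound $3528$ for canonical $4$-folds that are not Gorenstein.

Let us outline the proofs. For Theorem~\ref{gap}, we replace the singularity by a cone and take a terminalization of its index one cover. The valuation given by the grading is centered at an attracting fixed point, which has a neighborhood that is again a cone. This leaves only weighted homogeneous cDV hypersurfaces, and we handle them by Minkowski's theorem.

For Theorem~\ref{main}, we first make the Picard number minimal, as in \cite{JZZ}. Theorem~\ref{gap} bounds the slopes of foliations along the fibers of any Mori fiber space (Proposition~\ref{slope}), and slopes control the volume through jets. Foliations were used in this way in Picard number one in \cite{JLL, BY}. In higher Picard number we measure slopes against an average of curves coming from several Mori fiber spaces. In Picard number one, jets along the leaves give the exact constant.

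Section~\ref{sec2} collects the tools. Section~\ref{sec3} contains the proof of Theorem~\ref{gap} and a global version of it. Theorem~\ref{main} and Corollary~\ref{alpha} are proved in Section~\ref{sec4}.

\section{Preliminaries}\label{sec2}
Our terminology follows \cite{KM}. Put
\[
\gamma_j=\frac r{u_{j+1}}\quad(j\geq0),\qquad e_i=\gamma_{i-1}-\gamma_i=\frac r{u_i+1}\quad(i\geq 1).
\]
Then $1=\gamma_0\geq2\gamma_1$, $\gamma_1=\frac1{r+1}\geq3\gamma_2$, and
\begin{equation}\label{syl}
e_1+\dots+e_j=1-\gamma_j,\qquad e_1\cdots e_j=r^j\gamma_j.
\end{equation}

\subsection{Diophantine approximation}
Write $\sigma(v)$ for the sum of the coordinates of $v\in\bR^j$. The material of this subsection is familiar from the toric case (cf. \cite{Nil, Amb16}). We include the short proofs.

\begin{lem}\label{mink}
Let $b\in\bR^j_{>0}$ with $\sigma(b)=1-\alpha<1$, let $\Lambda\subset\bR^j$ be a lattice of covolume $I$, and let $0<\eta\leq1$. If $I\alpha<\eta^jb_1\cdots b_j$, then there is $0\neq v\in\Lambda$ with $\sigma(v)\geq0$ and
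\[
|v_i/b_i-\sigma(v)|<\eta\quad\text{for all }i.
\]
If $\Lambda\subset\bZ^j$, then all $v_i$ are positive.
\end{lem}
\begin{proof}
The map $v\mapsto v-\sigma(v)b$ has determinant $\alpha$. So the displayed inequalities define a symmetric convex set of volume $2^j\eta^jb_1\cdots b_j/\alpha>2^jI$, and Minkowski's theorem applies. If $v\in\bZ^j$, then $\sigma(v)=0$ would force $v=0$. Hence $\sigma(v)\geq1$ and $v_i>0$.
\end{proof}

\begin{definition}
A vector $b\in\bR^j_{>0}$ is \emph{admissible} if $\max_i v_i/b_i\geq\sigma(v)+\frac1r$ for every nonzero $v\in\bZ^j_{\geq0}$.
\end{definition}
Admissibility is preserved when coordinates are decreased or deleted.

\begin{lem}\label{adm}
Let $b\in\bR^j_{>0}$.
\begin{enumerate}
\item If $b$ is admissible, then $\sigma(b)\leq1-\gamma_j$.
\item If some lattice polytope in $\{x\in\bR^j_{\geq0}\mid b\cdot x=r\}$ contains a point $(z,\dots,z)$ with $z>r$, then $b$ is admissible.
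\end{enumerate}
\end{lem}
\begin{proof}
(1) If the claim fails, we may scale $b$ so that $1-\gamma_j<\sigma(b)<1$. Assume that $b_1\geq\dots\geq b_j$. Lemma~\ref{mink} with $\eta=\frac1r$ gives
\[
b_1\cdots b_j\leq r^j(1-\sigma(b))<e_1\cdots e_j.
\]
We now follow \cite{Sou}. Take the largest $k$ with $b_k\cdots b_j<e_k\cdots e_j$. Then $b_k\cdots b_l<e_k\cdots e_l$ for $k\leq l\leq j$. Since both sequences are non-increasing, this implies $b_k+\dots+b_j\leq e_k+\dots+e_j$. By induction $b_1+\dots+b_{k-1}\leq e_1+\dots+e_{k-1}$. Adding the two inequalities gives a contradiction.

(2) Let $0\ne v\in\bZ^j_{\geq0}$. Some vertex $x$ satisfies $v\cdot x>r\sigma(v)$, so $r\sigma(v)+1\leq v\cdot x\leq r\max_i v_i/b_i$.
\end{proof}

\subsection{Adjunction and cones}\label{adj}
Let $(G,\Sigma)$ be a $\bQ$-factorial dlt pair with $\Sigma$ reduced, and let $V$ be a stratum of $\Sigma$. Let $S\geq0$ be a Weil divisor on $G$, and let $H$ be a nef Cartier divisor on a resolution of $G$, with pushforward $H_G$. Suppose that for some $c>0$ the generalized pair $(G,\Sigma+cS+cH_G)$, with nef part $cH$, is lc. On a sufficiently high model, $H$ restricts to a nef Cartier divisor on a resolution of $V$. Denote its pushforward to $V$ by $H_V$. Repeated divisorial adjunction (\cite[\S3]{Sho}, \cite[\S4]{BZ}) gives an lc generalized pair
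\begin{equation}\label{adjunction}
(K_G+\Sigma+c(S+H_G))|_V\sim_\bR K_V+\Delta_V+c(\Gamma+H_V),
\end{equation}
where $\Delta_V$ and $\Gamma\geq0$ do not depend on $c$ and have the form
\begin{equation}\label{coeff}
\Delta_V=\sum_P\Big(1-\frac1{m_P}\Big)P,\qquad \Gamma=\sum_P\frac{k_P}{m_P}P,
\end{equation}
with $m_P\in\bZ_{>0}\cup\{\infty\}$ and $k_P\in\bZ_{\geq0}$. It is klt if the original generalized pair is plt. For a plt pair, it suffices that the divisors involved be $\bQ$-Cartier.

By a \emph{cone} we mean a normal affine variety whose coordinate ring has a grading $\bigoplus_{k\geq0}R_k$ with $R_0=\bC$. We write $\wt$ for the valuation given by the lowest degree. The following is the Seifert bundle construction \cite{Kol04}, combined with inversion of adjunction \cite{Kaw}.

\begin{lem}\label{cone}
Let $(Z,V)$ be a plt pair, where $V$ is a projective $\bQ$-Cartier prime divisor with different $\Delta_V$. Suppose that $Q=\pm V|_V$ is ample and that $-(K_V+\Delta_V)\sim_\bQ aQ$ with $a>0$. Let $\Gamma\sim_\bQ bQ$ be as in \eqref{coeff}, with $(V,\Delta_V+c\Gamma)$ lc. Then the cone
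\[
U=\operatorname{Spec}\bigoplus_{k\geq0} H^0(V,\lfloor kQ\rfloor)
\]
is klt, and $\Gamma$ pulls back to an invariant $\bQ$-Cartier Weil divisor $S_U$. The log discrepancy of $\wt$ for $(U,cS_U)$ is $a-cb$, and $(U,cS_U)$ is lc if $a-cb\geq0$.
\end{lem}
Here $Q$ is represented by a $\bQ$-divisor whose coefficient at each $P$ has denominator exactly $m_P$.

\subsection{Foliations and jets}
Let $X$ be a $\bQ$-factorial projective variety of dimension $n$ and let $\xi$ be a movable curve class. We use Harder--Narasimhan (HN) filtrations with respect to $\xi$, which are compatible with reflexive tensor operations \cite{GKP}. HN slopes are listed in non-increasing order, each repeated according to its rank. A foliation $\FF\subset T_X$ is \emph{algebraic} if it is tangent to the fibers of a rational map and has the same dimension as these fibers. We need two consequences of the work of Campana and P\u{a}un.

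\begin{lem}[{\cite[Theorems~1.1 and~3.4]{CP}, \cite[Proposition~4.1]{Dru}}]\label{CP}\leavevmode
\begin{enumerate}
\item A term of the HN filtration of $T_X$ whose slopes are all positive is an algebraic foliation.
\item Let $\pi\colon Y\to X$ be a resolution on which an algebraic foliation $\FF$ is induced by a morphism with general fiber $F$. Let $\Theta\geq0$ be a $\bQ$-divisor on $Y$ such that $(F,\Theta|_F)$ is lc and $K_F+\Theta|_F$ is big. Then $K_\FF+\pi_*\Theta$ is pseudo-effective.
\end{enumerate}
\end{lem}

The next lemma is a variant of the jet estimate of Bie and Yu \cite[Theorem~3.2]{BY}, which has its origin in \cite{RC}.

\begin{lem}\label{jets}
Let $L$ be a $\bQ$-divisor with $L\cdot\xi=1$, and let $\FF$ be a reflexive sheaf of rank $j$ with positive HN slopes $\beta_1,\dots,\beta_j$. For divisible $m$, let $\mathcal V_m$ be a sheaf of rank $N_m=(\nu+o(1))m^j/j!$, where $\nu>0$. Suppose that in codimension one $\mathcal V_m$ has a finite filtration whose $a$-th graded piece embeds in $\operatorname{Sym}^a\FF^*\otimes\OO_X(mL)$. If $c_1(\mathcal V_m)\cdot\xi\geq(\theta+o(1))mN_m$, then
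\[
\nu\,\beta_1\cdots\beta_j\leq\Big(\frac{(j+1)(1-\theta)}{j}\Big)^j.
\]
\end{lem}
\begin{proof}
The HN slopes of $\operatorname{Sym}^a\FF^*\otimes\OO_X(mL)$ are the numbers $m-\beta\cdot v$, where $v\in\bZ^j_{\geq0}$ and $\sigma(v)=a$. The degree of a subsheaf of rank $k$ is at most the sum of the $k$ largest slopes. Hence there are $N_m$ distinct vectors $v\in\bZ^j_{\geq0}$ on which the mean of $\beta\cdot v$ is at most $(1-\theta+o(1))m$. Counting lattice points in simplices shows that the $N_m$ smallest values of $\beta\cdot v$ have mean
\[
\Big(\frac j{j+1}+o(1)\Big)(j!\,N_m\,\beta_1\cdots\beta_j)^{1/j}.
\]
Let $m\to\infty$.
\end{proof}

We also use the following instance of Karamata's inequality. If $\beta,b\in\bR^n_{>0}$ are non-increasing and $\sigma(\beta)=\sigma(b)$, then
\begin{equation}\label{major}
\sum_{i>j}\beta_i\geq\sum_{i>j}b_i\ \text{ whenever }\beta_j>\beta_{j+1}\quad\Longrightarrow\quad\prod\beta_i\geq\prod b_i.
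\end{equation}
Indeed, the inequalities for the remaining $j$ follow by convexity.

\section{Log canonical thresholds on threefolds}\label{sec3}
We begin with a numerical statement on curves.

\begin{lem}\label{curve}
Let $V$ be a smooth projective curve, and let $\Delta_V,\Gamma$ be as in \eqref{coeff}. Let $c=\frac{1-t}r$ with $0<t<1$, and let $\ell\in\deg\Gamma+\bZ_{\geq0}$. Put $\kappa=-\deg(K_V+\Delta_V)$. If $(V,\Delta_V+c\Gamma)$ is lc and $c\ell\leq\kappa<\ell/r$, then $t\geq\gamma_2$.
\end{lem}
\begin{proof}
We have $\ell,\kappa>0$, so $V\simeq\bP^1$. Moreover $t\geq1-r\kappa/\ell$.

Suppose that some $m_P$ is infinite, or that $\Delta_V$ has three components. Then the multiplicities are $(\infty,m)$, $(2,2,m)$, $(2,3,3)$, $(2,3,4)$ or $(2,3,5)$. In each case $\kappa=1/m'$ and $\ell\in\frac1{2m'}\bZ$ for some integer $m'$. Hence $t\geq\frac1{2r+1}\geq\gamma_2$.

Otherwise $\kappa=\frac1{m_1}+\frac1{m_2}$ and $\ell=\frac{k_1}{m_1}+\frac{k_2}{m_2}+k$, with $k\in\bZ_{\geq0}$ and $ck_i\leq1$. We may assume that $t<\gamma_1$, so $k_i\leq r$. Put $b_i=r/(m_i\ell)$. Then $1-t\leq b_1+b_2<1$. The points $(k_1+km_1,k_2)$ and $(k_1,k_2+km_2)$ lie on the line $b\cdot x=r$. The segment joining them contains $(z,z)$ for $z=r/(b_1+b_2)>r$. So $b_1+b_2\leq1-\gamma_2$ by Lemma~\ref{adm}.
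\end{proof}

The essential case of Theorem~\ref{gap} is the following.

\begin{prop}\label{cdv}
Let $r\geq2$. Let $U$ be a $\bQ$-factorial Gorenstein terminal cone of dimension $3$, let $f$ be a homogeneous function on $U$, and let $c=\frac{1-\alpha}r$ with $0<\alpha<1$. Suppose that $(U,c\operatorname{div}f)$ is lc and that $\wt$ is an lc place. Then $\alpha\geq\gamma_3$.
\end{prop}
\begin{proof}
Suppose that $\alpha<\gamma_3$. The number $1/\gamma_3$ equals $903$ for $r=2$, equals $8164$ for $r=3$, and always exceeds $r^7$. Therefore
\begin{equation}\label{small}
\alpha<\frac1{110r^3}.
\end{equation}
Rescale the grading so that $\wt f=r$. We denote Newton polytopes by $P_f$, $P_g$, and write $\mathbf 1=(1,\dots,1)$.

If $U$ is smooth, then $U=\bC^3$ with a weight vector $\beta$ satisfying $\sigma(\beta)=1-\alpha$. Testing log canonicity on monomial valuations gives $\mathbf 1\in cP_f+\bR^3_{\geq0}$. Comparing weights, we get $\mathbf 1\in cP_f$. This contradicts Lemma~\ref{adm}.

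So $U=(g=0)\subset\bC^4$ is a weighted homogeneous isolated cDV singularity \cite[Corollary~5.38]{KM}. Let $\beta=(\beta_x,\beta_y,\beta_z,\beta_w)$ be the weights and let $d=\wt g$. Since $\wt$ is an lc place,
\[
\sigma(\beta)-d=1-\alpha.
\]
Lift $f$ to a homogeneous polynomial. By \cite{Kaw}, $(\bC^4,U+c\operatorname{div}f)$ is lc at the origin. As above, this gives
\begin{equation}\label{newton}
\mathbf 1\in P_g+cP_f.
\end{equation}
For $v\in\bZ^4_{\geq0}$, let $\deg_v$ denote the largest $v$-weight of a monomial of a polynomial. Put
\[
N(v)=\sigma(v)-\deg_vg,\qquad T(v)=\max_i v_i/\beta_i.
\]
By \eqref{newton}, $N(v)\leq c\deg_vf$. If $N(v)>0$, then $rN(v)+1\leq\deg_vf\leq rT(v)$. Thus
\begin{equation}\label{star}
T(v)\geq N(v)+\frac1r\quad\text{whenever }N(v)>0.
\end{equation}

If the quadratic part of $g$ has rank at least $2$, then $g=xy+h(z,w)$ in suitable homogeneous coordinates. Otherwise $g=x^2+h(y,z,w)$ with $\mult_0h=3$. In the latter case we choose $\beta_y\geq\beta_z,\beta_w$, so that $d\leq3\beta_y$. There are three cases.

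\medskip
{\bf Case 1}: $g=xy+h(z,w)$.
\medskip

The polynomial $h$ is reduced. If $h=h_1h_2$ were a nontrivial factorization, the divisors $(x=h_1=0)$ and $(y=h_2=0)$ would meet only at the origin, contradicting $\bQ$-factoriality. So we may take $h=z^b+w^a$ with $a>b\geq2$ coprime, and $\beta_x\leq\beta_y$. Put $p=\beta_x/d$ and $s=b/(a+b)$. Then
\[
p,s\leq\tfrac12,\qquad\beta_z=d/b=(1-\alpha)(1-s),\qquad\beta_w=d/a=(1-\alpha)s.
\]

If $\beta_x>r$, then $f\in\bC[z,w]$, and \eqref{newton} forces $(0,0,1,1)\in cP_f$. Lemma~\ref{adm} then gives $\alpha\geq\gamma_2$. Hence $\beta_x\leq r$.

For $0\neq k\in\bZ^4_{\geq0}$, consider
\[
v=\big(\max\{bk_1,ak_3\},\ \max\{bk_2,ak_4\},\ k_1+k_2,\ k_3+k_4\big).
\]
Then $N(v)=\sigma(k)$, and \eqref{star} shows that
\[
\big(p\beta_z,\ (1-p)\beta_z,\ p\beta_w,\ (1-p)\beta_w\big)
\]
is admissible. We claim that this implies
\begin{equation}\label{ps}
(1-\alpha)^2p(1-p)s(1-s)>r^2\alpha.
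\end{equation}
Both assertions are symmetric in $p$ and $s$, so to prove the claim we may assume that $p\leq s$. Lemma~\ref{adm}(1), applied to two coordinates and to one coordinate, gives
\[
(1-\alpha)(1-p)\leq1-\gamma_2,\qquad(1-\alpha)(1-s)^2\leq1-\gamma_1.
\]
By the first inequality,
\[
(1-\alpha)^2p(1-p)\geq(\gamma_2-\alpha)(1-\gamma_2)>u_3\gamma_3(1-\gamma_2).
\]
By the second, $s\geq\frac12(\gamma_1-\alpha)$, so $s(1-s)\geq\frac5{12}(\gamma_1-\alpha)\geq\frac13\gamma_1$. Finally,
\[
u_3\gamma_1(1-\gamma_2)=r(r^2+r+1-\gamma_1)\geq3r^2.
\]
This proves \eqref{ps}.

Now apply Lemma~\ref{mink} to the vector $(1-\alpha)(p,1-p)$, with $\eta=\frac1r$ and
\[
\Lambda=\Big\{\tfrac{a+b}{ab}(v_1,v_2)\ \Big|\ v_1,v_2\in\bZ,\ ab\text{ divides }v_1+v_2\Big\}.
\]
The covolume is $1/(s(1-s))$, so the hypothesis of the lemma is \eqref{ps}. We obtain $(v_1,v_2)\neq0$ and an integer $k\geq0$ with $v_1+v_2=kab$, such that both $v_1/\beta_x$ and $v_2/\beta_y$ differ from $k(a+b)$ by less than $\frac1r$. As $\beta_x\leq r$, the case $k=0$ is impossible. Hence $v_1,v_2>0$. For $v=(v_1,v_2,ka,kb)$ we have $N(v)=k(a+b)$ and
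\[
\frac{ka}{\beta_z}=\frac{kb}{\beta_w}=\frac{v_1+v_2}{\beta_x+\beta_y}.
\]
So $T(v)<N(v)+\frac1r$, contradicting \eqref{star}.

\medskip
{\bf Case 2}: $g=x^2+h$, and $y^3$ does not occur in $h$.
\medskip

Here $h$ has degree at most $2$ in $y$. Since $U$ is not singular along the $y$-axis, the coefficient of $y^2$ has a nonzero linear part, and we take this coefficient as the coordinate $z$. Thus
\[
g=x^2+y^2z+yA(z,w)+B(z,w).
\]
Put $b_1=\beta_z/2$ and $b_2=\beta_w$. Then $b_1+b_2=1-\alpha$.

Let $(k,l)\neq0$ be non-negative integers with $l$ even. Give $z,w$ the degrees $2k,l$, and put
\[
e=\max\{0,\ \deg A-2k,\ \tfrac12\deg B-k\},\qquad v=(e+k,\,e,\,2k,\,l).
\]
Then $\deg_vg=2e+2k$, so $N(v)=k+l$. Let $T_0=\max\{k/b_1,l/b_2\}$. We have $\deg A\leq T_0(\beta_y+\beta_z)$ and $\deg B\leq T_0(2\beta_y+\beta_z)$. Hence $e\leq T_0\beta_y+(T_0\beta_z-2k)$, and \eqref{star} gives
\begin{equation}\label{cD}
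T_0+\frac{\beta_z}{\beta_y}\Big(T_0-\frac k{b_1}\Big)\geq k+l+\frac1r.
\end{equation}

Taking $(k,l)=(1,0)$, we get $b_2\geq\gamma_1-\alpha\geq\frac1{2r}$. Taking $(k,l)=(0,2)$, we get
\[
1-\frac1{2r+1}\geq\frac{\beta_w\beta_y}{\beta_y+\beta_z}\geq\beta_w-\beta_z=1-\alpha-3b_1,
\]
so $b_1\geq\frac1{8r}$ by \eqref{small}. Put $\lambda=1+2\beta_z/\beta_y\leq3$. A vector as in Lemma~\ref{mink}, for $\Lambda=\bZ\times2\bZ$ and $\eta=1/(r\lambda)$, would violate \eqref{cD}. Therefore
\[
\alpha\geq\frac{b_1b_2}{2r^2\lambda^2}.
\]
If $b_1\geq\frac14$, then $b_1,b_2\geq\frac1{2r}$. So $b_1b_2\geq\frac1{3r}$ and $\alpha\geq\frac1{54r^3}$. If $b_1<\frac14$, then $\beta_z<\frac12$ and $\beta_y\geq b_2>0.748$, so $\lambda^2<5.5$. Also $b_1b_2\geq\frac1{8r}(1-\alpha-\frac1{8r})\geq\frac1{9r}$, so $\alpha\geq\frac1{99r^3}$. Both conclusions contradict \eqref{small}.

\medskip
{\bf Case 3}: $g=x^2+y^3+yA(z,w)+B(z,w)$.
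\medskip

Assume that $\beta_z\geq\beta_w$. We have $\beta_z+\beta_w=1-\alpha+d/6$ and $d=3\beta_y\geq3\beta_z$. Since $U$ is cDV, $\mult_0A\leq3$ or $\mult_0B\leq5$. Hence $d\leq5\beta_z$.

Let $e=\max\{3\deg_zA,2\deg_zB\}$, so that $e\leq2d/\beta_z\leq10$. For $v=(3e,2e,12,0)$ we have $N(v)=12-e>0$ and $T(v)=12/\beta_z$. By \eqref{star},
\[
\frac1r\leq\frac{12}{\beta_z}\Big(1-\beta_z+\frac d6\Big)=\frac{12(\alpha+\beta_w)}{\beta_z}.
\]
If $\beta_z\geq1.8$, this gives $\beta_w\geq\frac1{7r}$. If $\beta_z<1.8$, then $\beta_w\geq1-\alpha-\beta_z/2\geq\frac1{7r}$ as well.

Since $U$ is not singular along the $z$-axis, $h$ contains one of the monomials $z^k$, $z^kw$, $z^ky$, with $k\geq2$. Likewise it contains one of $w^l$, $w^lz$, $w^ly$, with $l\geq2$. The exponent vectors of these two monomials and of $y^3$ have determinant $D\geq3(kl-1)>0$. They lie in the simplex of vectors of weight at most $d$, so $D\leq d^3/(\beta_y\beta_z\beta_w)$. By Cramer's rule, $v=(2D/d)\beta$ is integral. As $T(v)=2D/d$ and $N(v)=(1-\alpha)T(v)$, \eqref{star} gives
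\[
\frac1\alpha\leq\frac{2rD}d\leq\frac{6rd}{\beta_z\beta_w}\leq210r^2\leq105r^3.
\]
This contradicts \eqref{small}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{gap}]
Write $c=\lct(V;S)=\frac{1-\alpha}r$. We must show that $\alpha\geq\gamma_j$. This is clear for $j=1$. Let $j\geq2$ and suppose that $\alpha<\gamma_j$. Taking general hyperplane sections and using induction, we see that $(V,cS)$ has no lc center of positive dimension.

Over a point that is an lc center, tie-breaking gives a plt blow-up whose exceptional divisor $E$ is an lc place (\cite[\S3.1]{Pro01}, \cite[Lemma~1]{Xu}). By adjunction, $(E,\Delta_E+c\Gamma)$ is lc, $K_E+\Delta_E+c\Gamma\sim_\bQ0$, and $\Gamma$ is $\bQ$-linearly equivalent to a positive multiple of the ample divisor $-E|_E$. If $j=2$, this contradicts Lemma~\ref{curve}.

Let $j=3$. By \cite{Kol94} we may assume that $r\geq2$. Lemma~\ref{cone} gives a klt cone $U$ and an lc pair $(U,cS_U)$ having $\wt$ as an lc place. These properties persist on the index one covers of $K_U$ and $S_U$, which are again cones. So we may assume that $U$ is Gorenstein, hence canonical, and that $S_U=\operatorname{div}f$ with $f$ homogeneous.

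Take a $\mathbb G_m$-equivariant $\bQ$-factorial terminalization $\widetilde U\to U$. It is crepant. So $\widetilde U$ is Gorenstein, and $(\widetilde U,c\operatorname{div}f)$ is lc with lc place $\wt$. By induction again, the center of $\wt$ on $\widetilde U$ is a point. By Sumihiro's theorem, this point has an invariant affine neighborhood $U'=\operatorname{Spec}R'$. The value of $\wt$ on a homogeneous element of $R'$ is its degree. Since $\wt$ has a center on $U'$, there are no negative degrees, and the center is $\operatorname{Spec}R'_0$. Hence $R'_0=\bC$ and $U'$ is a cone. This contradicts Proposition~\ref{cdv}.
\end{proof}

We will apply Theorem~\ref{gap} in the following global form.

\begin{thm}\label{global}
Let $Y$ be a smooth projective variety of dimension $j\in\{1,2,3\}$. Let $\Sigma$ be a reduced divisor, $S$ an effective Weil divisor, and $H$ a semi-ample Cartier divisor on $Y$. Put $M=\frac1r(S+H)$. Suppose that
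\begin{enumerate}
\item $\Sigma+S$ has simple normal crossing support, $\Sigma$ and $S$ have no common component, and the coefficients of $S$ are smaller than $r$;
\item $K_Y+\Sigma+M$ is $\bQ$-linearly equivalent to a big divisor supported on $\Sigma$.
\end{enumerate}
Then $K_Y+\Sigma+(1-\gamma_j)M$ is pseudo-effective.
\end{thm}
\begin{proof}
Otherwise $K_Y+\Sigma+(1-t)M$ is not pseudo-effective for some rational $t\in(0,\gamma_j)$. Put $c=\frac{1-t}r$. For a general effective $H'\sim_\bQ H$ with small coefficients, $(Y,\Sigma+c(S+H'))$ is dlt. By \cite{BCHM}, an MMP for this pair ends with a Mori fiber space. Let $G$ be its general fiber.

On $G$, both $-(K_G+\Sigma_G+(1-t)M_G)$ and $K_G+\Sigma_G+M_G$ are ample, and $\Sigma_G\neq0$ by (2). The pair $(G,\Sigma_G+c(S_G+H'_G))$ is dlt. Replacing $H'$ by the nef part $H$ does not decrease log discrepancies, so Section~\ref{adj} applies.

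If $\dim G=1$, then $\deg\Sigma_G=1$ and $(1-t)\deg M_G<1<\deg M_G$. Since $r\deg M_G\in\bZ$, we get $t>\gamma_1$, a contradiction.

Suppose that $\dim G=2$, or that $\dim G=3$ and $\Sigma_G$ is reducible. Note that in dimension $3$, $G$ is $\bQ$-factorial of Picard number one. So in both cases $\Sigma_G$ has a stratum of dimension one. Then \eqref{adjunction} and Lemma~\ref{curve} give $t\geq\gamma_2$, again a contradiction.

It remains to treat the case where $\dim G=3$ and $V=\Sigma_G$ is irreducible. The generalized pair in \eqref{adjunction} is then klt. We replace its nef part by an effective divisor, using the ladder argument of \cite{Amb99}. Let $\mu\colon W\to V$ be the minimal resolution. The restriction of $H$ pushes forward to a nef Cartier divisor $H_W$ on $W$. Write
\[
K_W+B+cH_W=\mu^*(K_V+\Delta_V+c(\Gamma+H_V)).
\]
Since $K_W+cH_W$ is $\mu$-nef, we have $B\geq0$. The pair $(W,B)$ is klt, and $-(K_W+B+cH_W)$ is nef and big. So $W$ is rational and $-K_W\cdot H_W\geq0$. By Riemann--Roch, $|H_W|\neq\emptyset$.

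We claim that $(W,B+cC)$ is klt for a general $C\in|H_W|$. If not, let $c'\leq c$ be the log canonical threshold, and let $Z\neq\emptyset$ be the reduced scheme defined by the multiplier ideal of $(W,B+c'C)$. As $c'<1$, Bertini's theorem shows that $Z$ lies in the base locus of $|H_W|$. Nadel vanishing gives $\chi(\OO_Z)=1$, and shows that $H^0(W,H_W)\to H^0(Z,H_W)$ is surjective. But $\dim Z\leq1$ and $H_W$ is nef, so $h^0(Z,H_W)\geq\chi(\OO_Z)=1$. This contradiction proves the claim.

Put $\Gamma'=\Gamma+\mu_*C$. It has the form \eqref{coeff}, and $(V,\Delta_V+c\Gamma')$ is klt. Apply Lemma~\ref{cone} to $(G,V)$ and $\Gamma'$, with $Q=V|_V$. The two ampleness conditions on $G$ say that $cb<a<b/r$. Hence $c\leq\lct(U;S_U)<\frac1r$. Theorem~\ref{gap} gives $t\geq\gamma_3$, a contradiction.
\end{proof}

\section{Proof of the main theorem}\label{sec4}

\subsection{A reduction step}
The Cartier index changes under the MMP, so we work with a weaker condition.

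\begin{definition}
An \emph{$r$-structure} on a $\bQ$-factorial projective variety $X$ consists of an effective Weil divisor $S$ with coefficients smaller than $r$, a log resolution $\pi\colon Y\to X$ of $(X,S)$, and a semi-ample Cartier divisor $H$ on $Y$, such that
\begin{equation}\label{struct}
K_Y+\sum E_i+\frac1r(S_Y+H)\sim_\bQ\sum a_iE_i\quad\text{with all }a_i>0.
\end{equation}
Here the $E_i$ are the $\pi$-exceptional prime divisors, and $S_Y$ is the strict transform of $S$.
\end{definition}

The condition is preserved when $Y$ is replaced by a higher log resolution and $H$ by its pullback. Using a common resolution, we see that an $r$-structure descends along any birational contraction to a $\bQ$-factorial projective variety. If $-K_X$ is big, an $r$-structure makes $X$ of Fano type. Then $X$ is a Mori dream space \cite{BCHM} and is rationally connected \cite{Zha}. We will prove the following.

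\begin{thm}\label{volume}
Let $X$ be a $\bQ$-factorial projective variety of dimension $n\in\{3,4\}$ with an $r$-structure. Then $\Vol(X,-K_X)\leq2u_n^2/r^{n+1}$.
\end{thm}

We may assume that $L=-K_X$ is big. Birational contractions do not decrease the anti-canonical volume. If $r=1$, then $S=0$, and the $a_i$ in \eqref{struct} are the log discrepancies of a generalized pair whose log canonical divisor $K_X+\pi_*H$ is an integral divisor class. In our application this class is linearly trivial, so the $a_i$ are integers. For $(n,r)=(3,1)$ in general, we can reach this situation by passing to the cyclic quasi-\'etale cover defined by the torsion class $K_X+\pi_*H$ and taking a small $\bQ$-factorialization. This does not decrease the volume. Then a $(-K_X)$-minimal model is a canonical weak $\bQ$-Fano $3$-fold, and the bound $72$ is \cite[Theorem~1.1]{JZZ}.

From now on we assume that $(n,r)\neq(3,1)$, so that $u_{n-1}\geq6$. We also replace $X$ by a $\bQ$-factorial projective birational contraction of the smallest possible Picard number. Then \emph{no MMP on $X$ contracts a divisor}.

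\subsection{Slopes of foliations}
By a \emph{fibration of $X$} we mean a Mori fiber space $g\colon X'\to Z$, where $X'$ is a small $\bQ$-factorial modification of $X$. It defines an algebraic foliation $\GG$ on $X$. A general complete intersection curve in a general fiber avoids any given subset of codimension two. So it defines a movable class $\xi_g$ on $X$, which we normalize by $L\cdot\xi_g=1$. For a foliation $\FF$ and a movable class $\xi$, put
\[
\delta(\FF,\xi)=c_1(T_X/\FF)\cdot\xi.
\]

\begin{prop}\label{slope}
Let $\FF$ be an algebraic foliation on $X$. Then $\delta(\FF,\xi_g)\geq0$. If $\GG\not\subset\FF$ and $\FF\cap\GG$ has rank $j$, then $\delta(\FF,\xi_g)\geq\gamma_j$.
\end{prop}
\begin{proof}
We may assume that $X=X'$. Put $\FF'=\FF\cap\GG$. On the curve defining $\xi_g$, the sheaf $T_X/\GG$ is trivial, so its quotients have non-negative degree. Hence
\[
\delta(\FF,\xi_g)\geq c_1(\GG/\FF')\cdot\xi_g=1+K_{\FF'}\cdot\xi_g.
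\]
This settles the cases $\FF'=\GG$ and $\FF'=0$.

In the remaining cases, $1\leq j\leq3$. Choose $Y$ in \eqref{struct} so that $\FF'$ is induced by a morphism $h\colon Y\to Y'$ with connected general fiber $F$. Let $A$ be a general very ample divisor on $Y'$. Since $\FF'\neq\GG$, the divisor $P=\pi_*h^*A$ dominates $Z$, and so it is $g$-ample. Thus $\pi^*P-h^*A$ is an exceptional divisor whose restriction to $F$ is big. It follows that $\sum a_iE_i|_F$ is big.

So Theorem~\ref{global} applies to $F$, with $\Sigma=\sum E_i|_F$. By the negativity lemma, $\pi^*L-\frac1r(S_Y+H)$ is $\bQ$-linearly equivalent to an effective divisor. Also $\pi^*L|_F$ is big. Therefore
\[
K_F+\Sigma+(1-\gamma_j+\epsilon)\pi^*L|_F
\]
is big for every rational $\epsilon>0$. Choose a divisor $A_Z$ on $Z$ such that $(1-\gamma_j+\epsilon)L+g^*A_Z$ is ample. Let $\Theta_0$ be a general effective representative of its pullback to $Y$, with small coefficients. Lemma~\ref{CP}(2), applied to $\Theta=\sum E_i+\Theta_0$, gives $K_{\FF'}\cdot\xi_g+1-\gamma_j+\epsilon\geq0$. Let $\epsilon\to0$.
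\end{proof}

\begin{prop}\label{balanced}
Let $\xi$ be a movable class with $L\cdot\xi=1$, such that $\delta(\FF,\xi)>0$ for every algebraic foliation $\FF\neq T_X$.
\begin{enumerate}
\item The HN slopes $\beta_1,\dots,\beta_n$ of $T_X$ are positive, and the terms of its HN filtration are algebraic foliations.
\item Suppose that each HN term $\FF$ of rank $j$ satisfies $\delta(\FF,\xi)\geq\gamma_j$ if $j\leq n-2$, and $\delta(\FF,\xi)\geq\frac12\gamma_{n-2}$ if $j=n-1$. Then $\Vol(X,L)<2u_n^2/r^{n+1}$.
\end{enumerate}
\end{prop}
\begin{proof}
(1) The largest HN term $\FF$ with positive slopes is algebraic by Lemma~\ref{CP}(1), and it satisfies $\delta(\FF,\xi)\leq0$. So $\FF=T_X$, and Lemma~\ref{CP}(1) applies to every term.

(2) We have $\sigma(\beta)=1$. Applying \eqref{major} to $b=(e_1,\dots,e_{n-2},\frac12\gamma_{n-2},\frac12\gamma_{n-2})$ and using \eqref{syl}, we get
\[
\beta_1\cdots\beta_n\geq\frac{r^{n+1}}{4u_{n-1}^3}.
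\]
On the smooth locus of $X$, filter $H^0(X,mL)\otimes\OO_X$ by the kernels of the jet maps. The $a$-th graded piece embeds in $\operatorname{Sym}^a\Omega_X\otimes\OO_X(mL)$. Lemma~\ref{jets} with $\theta=0$ gives
\[
\Vol(X,L)\leq\frac{(1+1/n)^n}{\beta_1\cdots\beta_n}<\frac{10u_{n-1}^3}{r^{n+1}}<\frac{2u_n^2}{r^{n+1}}.
\]
The last step uses $5u<(u+1)^2$ for $u\geq6$.
\end{proof}

\subsection{Higher Picard number case}

\begin{prop}\label{high}
If $\rho(X)\geq2$, then $\Vol(X,L)<2u_n^2/r^{n+1}$.
\end{prop}
\begin{proof}
Every fibration of $X$ has a base of positive dimension. Choose one, $g_1$, whose relative dimension $d$ is as large as possible.

Suppose that $g_1,\dots,g_k$ have been chosen, with bases $Z_1,\dots,Z_k$. Suppose also that the field $K_k=\bC(Z_1)\cap\dots\cap\bC(Z_k)$ contains a non-constant function. Let $P$ be a general level set of this function. A $(-P)$-MMP ends with a fibration $g_{k+1}$ for which $P$ is relatively ample, so $K_{k+1}\subsetneq K_k$. These fields are algebraically closed in $\bC(X)$, so the transcendence degree drops at each step. We therefore reach $K_s=\bC$ with $2\leq s\leq n-d+1$.

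Let $\GG_1,\dots,\GG_s$ be the corresponding foliations. No algebraic foliation other than $T_X$ contains all of them, and $\GG_k\not\subset\GG_i$ for $i<k$. Put
\[
\xi=\frac1s(\xi_{g_1}+\dots+\xi_{g_s}).
\]
Let $\FF$ be an algebraic foliation of rank $j$ with $0<j<n$. Write $\delta_k=\delta(\FF,\xi_{g_k})$ and $\delta=\delta(\FF,\xi)$. We use Proposition~\ref{slope} to verify the hypotheses of Proposition~\ref{balanced}.

First, $\FF$ fails to contain some $\GG_k$. Hence
\begin{equation}\label{average}
\delta\geq\frac{\gamma_{d-1}}{n-d+1}\geq\frac12\gamma_{n-2}.
\end{equation}
This gives positivity, and the required bound for $j=n-1$.

Next, let $j=1$. Then $\delta_k\geq\gamma_1$ unless $\GG_k=\FF$, which happens for at most one $k$. If it happens for some $k>1$, then $\FF\cap\GG_1=0$, so $\delta_1\geq1$. If it happens for $k=1$, then $d=1$ and $\delta_2\geq1$. Since $1\geq2\gamma_1$, we get $\delta\geq\gamma_1$ in all cases.

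Finally, let $n=4$ and $j=2$. If $d\leq2$, the first inequality in \eqref{average} gives $\delta\geq\min\{\frac14,\frac13\gamma_1\}\geq\gamma_2$. Suppose that $d=3$, so that $s=2$. If $\FF\not\subset\GG_1$, then $\delta_1\geq\gamma_1\geq2\gamma_2$. If $\FF\subset\GG_1$, then $\FF$ contains neither $\GG_1$ nor $\GG_2$, so $\delta_1,\delta_2\geq\gamma_2$. In either case $\delta\geq\gamma_2$.
\end{proof}

\subsection{Picard number one case}

\begin{prop}\label{one}
If $\rho(X)=1$, then $L^n\leq2u_n^2/r^{n+1}$.
\end{prop}
\begin{proof}
Take $\xi=L^{n-1}/L^n$. Applying Proposition~\ref{slope} to the map from $X$ to a point, we get $\delta(\FF,\xi)\geq\gamma_j$ for every algebraic foliation $\FF$ of rank $j<n$. By Proposition~\ref{balanced}, the HN slopes $\beta_i$ of $T_X$ are positive, and we may assume that there is an HN term $\FF$ of rank $n-1$. Applying \eqref{major} to $(e_1,\dots,e_{n-1},\gamma_{n-1})$ gives
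\begin{equation}\label{product}
\beta_1\cdots\beta_n\geq r^{n-1}\gamma_{n-1}^2=\frac{r^{n+1}}{u_n^2}.
\end{equation}

As $X$ is rationally connected, $\FF$ is induced by a map $\varphi\colon X\dashrightarrow\bP^1$ with irreducible general fiber. Let $F$ be the closure of this fiber, and put $\nu=L^{n-1}\cdot F$. In codimension one, $T_X/\FF$ embeds in $\varphi^*T_{\bP^1}$. Hence
\begin{equation}\label{last}
\beta_n\leq2\nu/L^n.
\end{equation}

Take a resolution $\pi\colon Y\to X$ such that $h=\varphi\circ\pi$ is a morphism. For large divisible $m$, put $\mathcal E_m=h_*\OO_Y(m\pi^*L)$. Its rank is $N_m=(\nu+o(1))m^{n-1}/(n-1)!$. Since $X$ has rational singularities, $H^1(\bP^1,\mathcal E_m)\subset H^1(Y,m\pi^*L)=0$. So
\[
\deg\mathcal E_m=h^0(X,mL)-N_m=(L^n+o(1))\frac{m^n}{n!},
\]
and
\[
c_1(\varphi^*\mathcal E_m)\cdot\xi=\frac\nu{L^n}\deg\mathcal E_m=\Big(\frac1n+o(1)\Big)mN_m.
\]

Consider the evaluation map $\varphi^*\mathcal E_m\to\OO_X(mL)$ on the open set where $X$ is smooth and $\varphi$ is a morphism. Vector fields in $\FF$ annihilate functions pulled back from $\bP^1$. So jets along $\FF$ are well defined on $\varphi^*\mathcal E_m$. Their kernels give a filtration whose $a$-th graded piece embeds in $\operatorname{Sym}^a\FF^*\otimes\OO_X(mL)$. The filtration reaches zero because the general fiber is irreducible. Lemma~\ref{jets}, with $j=n-1$ and $\theta=\frac1n$, gives
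\[
\nu\,\beta_1\cdots\beta_{n-1}\leq1.
\]
Together with \eqref{last} and \eqref{product}, this yields
\[
L^n\leq\frac2{\beta_1\cdots\beta_n}\leq\frac{2u_n^2}{r^{n+1}}.\qedhere
\]
\end{proof}

Propositions~\ref{high} and~\ref{one} prove Theorem~\ref{volume}.

\subsection{Proofs of Theorem~\ref{main} and Corollary~\ref{alpha}}

\begin{proof}[Proof of Theorem~\ref{main}]
Replace $X$ by a small $\bQ$-factorialization, and take a log resolution $\pi$ of $(X,\Delta)$. By the base point free theorem, $S=r\Delta$ and $H=-r\pi^*(K_X+\Delta)$ form an $r$-structure. Since $(-K_X-\Delta)^n\leq\Vol(X,-K_X)$, the bound follows from Theorem~\ref{volume}.

For the weighted projective space in the statement, the weights divide $2u_n$, and their sum is $2u_n/r$ by \eqref{syl}. So $-rK_X\sim\OO(2u_n)$ is Cartier. The product of the weights is $(2u_n)^{n-1}r/u_n$, which gives $(-K_X)^n=2u_n^2/r^{n+1}$.
\end{proof}

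\begin{proof}[Proof of Corollary~\ref{alpha}]
Suppose that $t=\lct(X,\Delta;D)<\gamma_3$. Take a general effective $A\sim_\bQ-(K_X+\Delta)$ with small coefficients. Let $(X',\Theta)$ be a $\bQ$-factorial dlt modification of $(X,\Delta+tD+(1-t)A)$, and put $E=\lfloor\Theta\rfloor\neq0$. A $(K_{X'}+\Theta-\epsilon E)$-MMP ends with a Mori fiber space $X''\to Z$ on which the transforms of $E$ and $A$ are relatively ample. Let $G$ be its general fiber.

Take a common log resolution $Y$ of these models, and let $F$ be the general fiber of $Y\to Z$. On $Y$, let $\Sigma$ be the reduced divisor formed by the strict transform of $E$ and all divisors exceptional over $X''$. It contains every divisor exceptional over $X$. Let $S$ be the strict transform of $r\Delta$ with the components of $\Sigma$ removed. Let $H$ be the pullback of $-r(K_X+\Delta)$, and put $M=\frac1r(S+H)$.

As $(X,\Delta)$ is klt, $K_Y+\Sigma+M$ is $\bQ$-linearly equivalent to an effective divisor with support $\Sigma$. Its restriction to $F$ is big. By Theorem~\ref{global}, $(K_Y+\Sigma+(1-\gamma_3)M)|_F$ is pseudo-effective. On the other hand, its pushforward to $G$ is $\bQ$-linearly equivalent to $-(\gamma_3-t)A_G$ minus an effective divisor, where $A_G$ is the ample transform of $A$. This is a contradiction.

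Finally, take $X=\bP\big(1,\frac{u_4}{u_3+1},\frac{u_4}{u_2+1},\frac{u_4}{u_1+1}\big)$. Then $rK_X$ is Cartier and $-K_X\sim\frac{u_4}r(x_0=0)$. So the constant cannot be improved.
\end{proof}

\end{document}
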